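\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[hidelinks]{hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\tX}{\widetilde X}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\IH}{I\!H}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ind}{Ind}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

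\title{Hodge-to-singular correspondence for Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We extend the Hodge-to-singular correspondence of Mauri and Migliorini from the Hitchin system to every Lagrangian fibration, over the whole base. If the total space is smooth, its cohomology is a direct sum of intersection cohomology groups of the closures of the symplectic leaves of a compactified Picard variety. The coefficients are finite local systems, built from the divisors of smallest possible log discrepancy and from the residues of a Brauer class. This is a special case of a duality between Lagrangian fibrations with arbitrary symplectic singularities. We also prove that the dual fibration always exists.
\end{abstract}
\maketitle

Let $f\colon X\to B$ be a Lagrangian fibration of a smooth symplectic variety. The decomposition theorem splits $Rf_*\QQ_X$ into intersection complexes. Some of them are determined by the cohomology of the smooth fibres. The others are supported on proper subvarieties of $B$, and the basic problem is to explain where these come from.

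For the Hitchin fibration, Mauri and Migliorini \cite{MM} found an unexpected answer. Let $M(n,d)$ be the moduli space of semistable Higgs bundles of rank $n$ and degree $d$ on a curve of genus $g\ge2$, and let $e$ be coprime to $n$. Over the locus of reduced spectral curves, the cohomology of the smooth space $M(n,e)$ is a sum of intersection cohomology groups of the strata of the singular space $M(n,d)$, with coefficients in certain local systems. They call this the \emph{Hodge-to-singular correspondence}. Their proof uses versal deformations of nodal curves and the hypertoric structure of the singularities. The work of Davison, Hennecart and Schlegel Mejia \cite{DHS}, together with that of Kinjo and Koseki \cite{KK}, extends it to the whole Hitchin base by means of cohomological Hall algebras. Both approaches need the spaces to be moduli spaces of sheaves.

In this article we show that the correspondence holds for all Lagrangian fibrations. The role of $M(n,d)$ is played by a symplectic compactification $Y$ of a component of the relative Picard scheme of $f$. We assume nothing on the singular fibres of $f$, and the singularities of $Y$ need not be quotient singularities or admit symplectic resolutions. The local systems are defined intrinsically, by the singularities of $Y$ and the obstruction to a Poincar\'e bundle. In this form the correspondence is a topological mirror symmetry in the sense of Hausel and Thaddeus \cite{HT}, with a mirror that is in general not an orbifold.

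\section{Main results}\label{sec:main}

\subsection{Hodge-to-singular correspondence}
Varieties are complex and quasi-projective. A \emph{symplectic variety} is a normal variety $X$, of dimension $2m$, with an algebraic symplectic form $\omega$ on $X_{\reg}$ which extends to a regular form on a resolution \cite{Bea}. A \emph{Lagrangian fibration} is a projective surjective morphism $f\colon X\to B$ onto a normal variety, with connected fibres and Lagrangian general fibre. Its generic fibre is a torsor $P$ under an abelian variety $A$ over $K=\CC(B)$. A \emph{twisted} symplectic variety, or Lagrangian fibration, is one endowed with a class $\alpha\in\Br(X_{\reg})$.

By Kaledin \cite{Kal}, $X$ is a finite union of symplectic leaves. We write $\codim L=2c_L$ for a leaf $L$, and we call $L$ \emph{singular} if $L\neq X_{\reg}$. The log discrepancy of a prime divisor $E$ over $X$ is $a(E)=1+\operatorname{ord}_E(\omega^m)$. If the centre of $E$ is the closure of a singular leaf $L$, then $a(E)\ge c_L$, and equality holds for only finitely many $E$; see Proposition \ref{prop:bound}. The residue $\partial_E\alpha\in H^1(\CC(E),\QQ/\ZZ)$ defines a rank one local system $\cR_E$ of finite order on a dense open subset of $E$. We use coefficients in a cyclotomic field $\Bbbk\subset\CC$ over which these local systems are defined, and we set $\langle c\rangle=[-2c](-c)$.

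\begin{defn}\label{def:springer}
A prime divisor $E$ over $X$ is \emph{critical} for the singular leaf $L$ if its centre is $\overline L$ and $a(E)=c_L$. Let $\cL_L$ be the local system on $L$ whose stalk at a general point $x$ is
\[
\cL_{L,x}=\bigoplus_{E\text{ critical for }L}H^0(E_x,\cR_E),
\]
where $E_x$ is a small dense open subset of the fibre of $E$ over $x$. For $L=X_{\reg}$, let $\cL_L=\Bbbk$. The \emph{Springer complex} of $(X,\alpha)$ is
\[
\cS(X,\alpha)=\bigoplus_L\IC(\overline L,\cL_L)\langle c_L\rangle .
\]
\end{defn}

If $X$ is smooth, then $\cS(X,\alpha)=\Bbbk_X$. If $X$ has a symplectic resolution $\rho$, then $\cS(X,0)\simeq R\rho_*\Bbbk$, which explains the name; see Example \ref{ex:res}.

\begin{thm}[Hodge-to-singular correspondence]\label{thm:hts}
Let $f\colon X\to B$ be a Lagrangian fibration with $X$ smooth and generic fibre $P$. Let $Q$ be a geometrically connected component of the Picard scheme of $P$, for instance $\Pic^0(P)$. Let $\beta\in\Br(Q)$ be the obstruction to a universal line bundle on $P\times_KQ$.
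\begin{enumerate}
\item There is a Lagrangian fibration $f'\colon Y\to B$ with generic fibre $Q$ such that $\beta$ extends to $Y_{\reg}$.
\item For any such $Y$ there is an isomorphism in $D^b\mathrm{MHM}(B)$
\[
Rf_*\Bbbk_X\simeq\bigoplus_{L\text{ leaf of }Y}Rf'_*\IC(\overline L,\cL_L)\langle c_L\rangle .
\]
\end{enumerate}
In particular $H^k(X,\Bbbk)\simeq\bigoplus_L\IH^{k-2c_L}(\overline L,\cL_L)(-c_L)$ as mixed Hodge structures, compatibly with the perverse filtrations.
\end{thm}

\subsection{Duality for singular fibrations}
Theorem \ref{thm:hts} follows from a symmetric statement in which both sides may be singular.

\begin{defn}\label{def:dual}
Let $P$ and $Q$ be torsors under an abelian variety $A$ and its dual $A^\vee$, and let $\alpha\in\Br(P)$ and $\beta\in\Br(Q)$ be classes that vanish over the algebraic closure. The pairs $(P,\alpha)$ and $(Q,\beta)$ are \emph{dual} if $P\times Q$ carries a $(\beta-\alpha)$-twisted line bundle which, over the algebraic closure, is the Poincar\'e bundle up to line bundles pulled back from the factors.
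\end{defn}

\begin{thm}[Duality]\label{thm:dual}
Let $f\colon(X,\alpha)\to B$ and $f'\colon(Y,\beta)\to B$ be twisted Lagrangian fibrations whose generic fibres are dual. Then
\[
Rf_*\cS(X,\alpha)\simeq Rf'_*\cS(Y,\beta)\qquad\text{in }D^b\mathrm{MHM}(B).
\]
\end{thm}

No compatibility between the two symplectic forms is required.

\begin{thm}[Existence of the dual]\label{thm:exist}
Let $f\colon(X,\alpha)\to B$ be a twisted Lagrangian fibration, and let $(Q,\beta)$ be dual to its generic fibre. Then $(Q,\beta)$ is the generic fibre of a twisted Lagrangian fibration over $B$.
\end{thm}

For orbifolds, Groechenig, Wyss and Ziegler \cite{GWZ1,GWZ2} proved mirror symmetry statements of this kind by $p$-adic integration. Integrals twisted by a Brauer class have also been studied on singular moduli spaces \cite{COW,GWZ3}, and Maneval \cite{Man} proved their equality for $\mathrm{SL}_n$ and $\mathrm{PGL}_n$ Higgs bundles in arbitrary degree. For a general singularity such an integral is an infinite series, like Batyrev's stringy invariant \cite{Bat}, and it has no evident cohomological meaning. The point of Theorem \ref{thm:dual} is that on a symplectic variety the leading term of this series defines a perverse sheaf, and that for a Lagrangian fibration the leading term is enough.

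\subsection{Dependence on the torsor}
For the Hitchin fibration, a change of degree changes the torsor $P$ and leaves $A$ fixed. The independence of $H^*(M(n,e))$ of the coprime degree $e$ has the following general form.

\begin{thm}\label{thm:chi}
Let $f\colon X\to B$ be a Lagrangian fibration with generic fibre $P$. Let $P'$ be an $A$-torsor which generates the same subgroup of $H^1(K,A)$ as $P$. Then $P'$ is the generic fibre of a Lagrangian fibration $f'\colon X'\to B$, and for any such fibration
\[
Rf_*\cS(X,0)\simeq Rf'_*\cS(X',0).
\]
\end{thm}

\subsection{Some applications}
Davison \cite{Dav} and Kinjo and Koseki \cite{KK} showed by Donaldson--Thomas theory that the intersection cohomology of $M(n,d)$ is a direct summand of the cohomology of $M(n,e)$. The first part of the next corollary extends this to all Lagrangian fibrations.

\begin{cor}\label{cor:summand}
In the situation of Theorem \ref{thm:hts}:
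\begin{enumerate}
\item $Rf'_*\IC(Y,\QQ)$ is a direct summand of $Rf_*\QQ_X$, and its complement is supported on the image of the singular locus of $Y$;
\item if $\beta=0$, then $f'(\overline L)$ is a support of $Rf_*\QQ_X$ for every leaf $L$ of $Y$ that has a critical divisor.
\end{enumerate}
\end{cor}

We return to Higgs bundles. Let $\chi$ denote the Hitchin map, and let $\theta_d\in\Br(M(n,d)_{\reg})$ be the class of the $\mathbb G_m$-gerbe of stable Higgs bundles.

\begin{thm}[Dolbeault moduli spaces]\label{thm:hitchin}
For all integers $d$ and $e$ there is an isomorphism over the whole Hitchin base
\[
R\chi_*\cS(M(n,e),-d\theta_e)\simeq R\chi_*\cS(M(n,d),e\theta_d).
\]
Let $L\subset M(n,d)$ be a leaf of sums of $r\geq2$ distinct stable Higgs bundles. The critical divisors of a slice to $L$ correspond to the cyclic orders on the summands. The monodromy of $\cL_L$ factors through the permutations of the summands, and it is given by $\Ind_{C_r}^{\mathfrak S_r}\zeta^e$, where $C_r$ is generated by an $r$-cycle and $\zeta$ is a primitive character.
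\end{thm}

For $e$ coprime to $n$ we recover \cite[Thm 1.1]{MM} by restriction to the reduced locus. The theorem also explains the induced representation found in \cite[Cor. 6.20]{dCHM}: the cyclic group is the stabiliser of a divisor, and its character is the residue of the Brauer class.

Theorem \ref{thm:dual} also applies, with $\alpha=\beta=0$, to the neutral components of the Dolbeault moduli spaces of two Langlands dual semisimple groups. These are symplectic varieties by \cite{HSS} and Simpson's isosingularity principle \cite{Sim}, and their generic Hitchin fibres are dual abelian varieties by \cite{DP}.

The isomorphisms that we construct are not canonical. We do not address the full support question for $M(n,0)$ raised in \cite{MM}, for which a proof has been proposed in \cite{CX}.

\subsection{Strategy}
We first show that $Rf_*\cS(X,\alpha)$ is a sum of Ng\^o strings. It is then determined by the smooth fibres and by its cohomology sheaf in the top degree $2m$, a principle already used in \cite{Ngo,dCRS,dCHM}. Next we identify the trace of Frobenius on this sheaf with the leading term of a $p$-adic integral over the tube around a fibre. This rests on two inequalities that balance each other: a leaf $L$ meets a fibre in dimension at most $m-c_L$, and a divisor centred on $\overline L$ has log discrepancy at least $c_L$. Finally, the integrals on dual fibrations agree by Tate duality, as in \cite{GWZ1}. The same identity, over the divisors of $B$, gives what is needed to construct the dual by the minimal model program.

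\subsection{Outline}
\begin{itemize}
\item In Section \ref{sec:leaves} we prove the two inequalities and compute the top cohomology sheaf.
\item In Section \ref{sec:ngo} we decompose $Rf_*\cS(X,\alpha)$ into Ng\^o strings.
\item In Section \ref{sec:vol} we compare top cohomology sheaves by $p$-adic integration.
\item In Section \ref{sec:proofs} we prove the results stated above.
\end{itemize}

\subsection{Notation}
The complex $\IC(Z,\cL)$ restricts to $\cL$, placed in degree zero, on a dense open subset of $Z$. Mixed Hodge modules \cite{Sai} have coefficients in $\Bbbk$, and a local system with finite monodromy is given the Hodge type $(0,0)$. Thus $\cS(X,\alpha)$ is pure of weight zero. We write $F_b$ for the reduced fibre of $f$ over $b$, and $B^\circ$ for a smooth dense open subset of $B$ over which the fibrations under discussion are smooth. For a class $\gamma$ in the Brauer group of a $p$-adic field, we put $\mathbf e(\gamma)=\exp(2\pi i\operatorname{inv}\gamma)$.

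\section{Leaves and critical divisors}\label{sec:leaves}

\subsection{An equivariant resolution}\label{sec:resolution}
Let $(X,\alpha)$ be a twisted symplectic variety. We recall the following from \cite[\S2]{Kal}. The leaves are the connected components of the smooth parts of the iterated singular loci of $X$. Each leaf $L$ carries a symplectic form $\omega_L$ induced by the Poisson bracket of $X$, and the Hamiltonian vector fields $\xi_h$ of the local functions $h$ span its tangent spaces. In particular, the flow of any local vector field preserves the leaves, and the Hamiltonian flows trivialise the stratification locally along each leaf.

Let $\pi\colon\tX\to X$ be the functorial resolution of $X$, followed by the functorial principalisation of the product of the ideals of the closures of the singular leaves \cite[Ch. 3]{Kol2}. It is projective and an isomorphism over $X_{\reg}$. The preimage of the singular locus is a simple normal crossing divisor $\sum E_i$, and $\pi^{-1}(\overline L)$ is a union of some of the $E_i$ for every singular leaf $L$. We put
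\[
a_i=a(E_i),\qquad E_I^\circ=\bigcap_{i\in I}E_i\setminus\bigcup_{i\notin I}E_i,\qquad E_\emptyset^\circ=X_{\reg}.
\]
By functoriality the fields $\xi_h$ lift to vector fields on $\tX$ tangent to every $E_i$; see \cite[3.9]{Kol2}. Their flows show that each non-empty $E_I^\circ$ is a smooth, locally trivial fibration over a single leaf.

By purity \cite[\S3.7]{CTS}, the residue of $\alpha$ along $E_i$ defines a local system $\cR_i$ on all of $E_i^\circ$. We set $\cR_\emptyset=\Bbbk$.

The variety $X$ has rational singularities and trivial canonical sheaf. Hence, for a Lagrangian fibration $f$, the sheaves $R^kf_*\cO_X$ are higher direct images of the canonical sheaf of $\tX$. They are torsion free by Koll\'ar's theorem \cite{Kol1}.

\subsection{Two inequalities}
The next lemma is standard; the argument is that of \cite{Mat,Kal}.

\begin{lem}\label{lem:isotropic}
Let $V\subset\tX$ be an irreducible subvariety which is mapped to a point by $\pi$, or by $f\pi$ for a Lagrangian fibration $f$. Then $\omega$ vanishes on $V_{\reg}$.
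\end{lem}

\begin{proof}
Let $\varphi$ be $\pi$ or $f\pi$. The Dolbeault class of $\overline\omega$ defines a section of the analytic sheaf $R^2\varphi_*\cO_{\tX}$. In the first case this sheaf is zero. In the second case it is torsion free, and the section vanishes generically because the general fibre is Lagrangian. So the class of $\overline\omega$ vanishes near each fibre of $\varphi$, and hence on a resolution of the projective variety $\overline V$. By Hodge theory the form $\overline\omega$ itself vanishes there.
\end{proof}

The first part of the following proposition is close to arguments of Beauville \cite{Bea} and Namikawa \cite{Nam}. For the second part compare \cite[\S3]{MM}.

\begin{prop}\label{prop:bound}
\begin{enumerate}
\item If the centre of a prime divisor $E$ over $X$ is the closure of a singular leaf $L$, then $a(E)\ge c_L$. If equality holds, then $E$ is one of the $E_i$.
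\item If $f\colon X\to B$ is a Lagrangian fibration, then $\dim(L\cap F_b)\le m-c_L$ for every leaf $L$ and every $b\in B$. The general fibre is an abelian variety contained in $X_{\reg}$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $E_i^\circ$ lies over $L$, and put $c=c_L$. The tangent spaces of $E_i^\circ$ are spanned by the $\pi$-vertical vectors and the lifts of the $\xi_h$. For vertical $v,v'$ we have $\omega(v,v')=0$ by Lemma \ref{lem:isotropic}. The identity $\iota_{\xi_h}\omega=dh$ holds on $\tX$ by density, so $\omega(\xi_h,v)=0$, and $\omega(\xi_h,\xi_{h'})$ is given by the Poisson bracket. Therefore
\begin{equation}\label{eq:pullback}
\omega|_{E_i^\circ}=\pi^*\omega_L .
\end{equation}
In local coordinates in which $E_i=\{t=0\}$, write $\omega=\omega_0+dt\wedge\vartheta+t\omega_1$, where $\omega_0$ involves neither $t$ nor $dt$. By \eqref{eq:pullback}, $\omega_0^{m-c+1}=0$. A non-zero term in the expansion of $\omega^m$ has at most $m-c$ factors $\omega_0$ and at most one factor $dt\wedge\vartheta$. So $\omega^m$ is divisible by $t^{c-1}$, that is, $a_i\ge c$.

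Any other divisor $E$ with centre $\overline L$ is exceptional over $\tX$, and its centre on $\tX$ lies in some $E_i$ with centre $\overline L$. Since $\operatorname{div}(\omega^m)$ is effective, $a(E)\ge2+(a_i-1)>c$. This proves (1).

By Lemma \ref{lem:isotropic} and \eqref{eq:pullback}, $L\cap F_b$ is isotropic in $L$, which gives the inequality in (2). The functions pulled back from $B$ commute for the Poisson bracket, so $\dim f(L)\le m-c_L$. Thus no singular leaf dominates $B$, and the general fibre is an abelian variety by the Liouville--Arnold theorem.
\end{proof}

It follows that $\cL_L=\bigoplus_i(\pi|_{E_i^\circ})_*\cR_i$, where the sum runs over the divisors that are critical for $L$. This is a local system on the whole of $L$, with finite monodromy. The Verdier dual of $\cS(X,\alpha)$ is $\cS(X,-\alpha)[4m](2m)$.

\begin{exa}\label{ex:res}
Let $\rho\colon X'\to X$ be a symplectic resolution. It is semismall \cite{Kal} and locally trivial along the leaves, so $\rho^{-1}(L)$ has codimension at least $c_L$. On a smooth variety, the log discrepancy of a divisor is at least the codimension of its centre, with equality only for the divisor obtained by blowing up the centre. Hence the critical divisors for $L$ correspond to the components of $\rho^{-1}(L)$ of codimension $c_L$. The decomposition theorem for semismall maps then gives $\cS(X,0)\simeq R\rho_*\Bbbk$. For quotient singularities, this is the use of valuations made in the symplectic McKay correspondence \cite{Kal2}.
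\end{exa}

\subsection{The top cohomology sheaf}
Let $f\colon(X,\alpha)\to B$ be a twisted Lagrangian fibration. Put
\begin{equation}\label{eq:T}
d_I=m+\sum_{i\in I}(a_i-1),\qquad
\cT=\bigoplus_{|I|\le1}R^{2d_I}(f\pi|_{E_I^\circ})_!\,\cR_I(d_I).
\end{equation}

\begin{lem}\label{lem:dI}
The fibres of $E_I^\circ\to B$ have dimension at most $d_I$. Equality can hold only if $I=\emptyset$, or if $I=\{i\}$ and $E_i$ is critical.
\end{lem}

\begin{proof}
For $I=\emptyset$ this is Proposition \ref{prop:bound}(2). Otherwise let $E_I^\circ$ lie over $L$. Its fibres over $L$ have dimension $2c_L-|I|$, so its fibres over $B$ have dimension at most $m+c_L-|I|$. Some $E_i$ with $i\in I$ has centre $\overline L$, and so $a_i\ge c_L$. All the other $a_j$ are at least $1$.
\end{proof}

\begin{prop}\label{prop:top}
We have $R^kf_*\cS(X,\alpha)=0$ for $k>2m$, and $R^{2m}f_*\cS(X,\alpha)(m)\simeq\cT$.
\end{prop}

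\begin{proof}
Fix a leaf $L$. Put $c=c_L$, $\mathcal I=\IC(\overline L,\cL_L)\langle c\rangle$ and $\partial L=\overline L\setminus L$. On a leaf $L'\subset\partial L$ the cohomology sheaves of $\mathcal I$ are locally constant. By the support condition they vanish in degrees $\ge2c_{L'}$. Proposition \ref{prop:bound}(2) then gives
\[
H^k(F_b\cap\partial L,\mathcal I)=0\ \text{ for }k\ge2m,\qquad H^k_c(F_b\cap L,\mathcal I)=0\ \text{ for }k>2m .
\]
This proves the vanishing and leaves the exact sequence
\[
H^{2m-1}(F_b\cap\partial L,\mathcal I)\to H_c^{2m}(F_b\cap L,\mathcal I)\to H^{2m}(F_b,\mathcal I)\to0 .
\]
The first group has weights at most $2m-1$. The second is a top compactly supported cohomology group, pure of weight $2m$. So the first arrow is zero, and
\[
R^{2m}f_*\mathcal I(m)\simeq R^{2m-2c}(f|_L)_!\cL_L(m-c).
\]
For $L=X_{\reg}$ this is the term $I=\emptyset$ of \eqref{eq:T}. If $E_i$ is critical for $L$, then $E_i^\circ\to L$ is smooth of relative dimension $2c-1$. As $\cR_i$ has finite monodromy, $(\pi|_{E_i^\circ})_*\cR_i\simeq R^{4c-2}(\pi|_{E_i^\circ})_!\cR_i(2c-1)$. Since $d_i=(m-c)+(2c-1)$, the Leray spectral sequence gives the term $I=\{i\}$. The remaining terms of \eqref{eq:T} vanish by Lemma \ref{lem:dI}.
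\end{proof}

\section{Ng\^o strings for the Springer complex}\label{sec:ngo}

In this section $f\colon(X,\alpha)\to B$ is a twisted Lagrangian fibration and $\cS=\cS(X,\alpha)$. We follow Ng\^o's method \cite{Ngo}, in which a freeness property is played against a bound on the cohomological degrees. It was adapted to intersection complexes in \cite{MS,MM}. De Cataldo, Kim and Schnell \cite{dCKS} carried it out for the intersection complex of any Lagrangian fibration with smooth base. We need coefficients and a normal base, so we give a proof in which a local action of a compact torus replaces the group scheme.

\subsection{The first cohomology of the fibres}
Let $j\colon B^\circ\to B$ be the inclusion and $\mathbb V=R^1f_*\QQ|_{B^\circ}$. Fix an $f$-ample line bundle $\eta$. Up to sign, the form $\psi(u,v)=\int u\,v\,c_1(\eta)^{m-1}$ polarises $\mathbb V$. For an irreducible closed subvariety $Z\subset B$, let $Z^\circ$ denote a sufficiently small dense open subset, and put
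\[
\mathbb H_Z=\Gr_1^W\big(\mathcal H^0\IC(B,\mathbb V)|_{Z^\circ}\big).
\]
This variation of Hodge structure depends only on the isogeny class of $A$.

\begin{lem}\label{lem:H1}
\begin{enumerate}
\item $R^1f_*\QQ\simeq j_*\mathbb V=\mathcal H^0\IC(B,\mathbb V)$, compatibly with the mixed Hodge structures on the stalks.
\item The radical of $\psi$ on $H^1(F_b,\QQ)$ is $W_0H^1(F_b,\QQ)$.
\item $\operatorname{rank}\mathbb H_Z\ge2\dim Z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Since $f_*\cO_X=\cO_B$, the exponential sequence embeds $R^1f_*\ZZ$ in the torsion free sheaf $R^1f_*\cO_X$. So $R^1f_*\QQ\to j_*\mathbb V$ is injective. In the same way $R^1\pi_*\ZZ=0$, so that $R^1f_*\QQ=R^1(f\pi)_*\QQ$. Surjectivity and the compatibility follow, because $\IC(B,\mathbb V)[-1]$ is a direct summand of $R(f\pi)_*\QQ_{\tX}$.

(2) Choose a germ of curve through $b$ that meets $B^\circ$. The specialisation map from $H^1(F_b,\QQ)$ to the limit mixed Hodge structure $H^1_{\lim}$ is a morphism of mixed Hodge structures. It is injective by (1), and its image lies in $W_1$. In $H^1_{\lim}$ the subspace $W_0$ is orthogonal to $W_1$, and $\psi$ polarises $\Gr^W_1$. So $\psi$ is non-degenerate on the Hodge substructure $\Gr_1^WH^1(F_b,\QQ)$.

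(3) Let $b\in Z$ be general. By Sard's theorem, for every leaf $L$ and every $x\in L\cap F_b$, the differential of $f|_L$ at $x$ has rank at least $\dim Z$. This rank is the dimension of the span at $x$ of the fields $\xi_{f^*h}$, for $h\in\cO_{B,b}$. These fields commute and their flows preserve $F_b$. Let $G\subset\operatorname{Aut}^0(F_b)$ be the Zariski closure of the group that they generate. It is connected and commutative, and all its orbits have dimension at least $\dim Z$.

By Borel's theorem the maximal connected affine subgroup of $G$ has a fixed point. The $G$-orbit $O$ of this point is an abelian variety. The composite
\[
G\to\Pic^0(F_b)\to\Pic^0(O),\qquad\gamma\mapsto\gamma^*\eta\otimes\eta^{-1},
\]
is surjective, since $\eta$ is ample on $O$. Hence $\Pic^0(F_b)\to\Pic^0(O)$ is a surjection of connected algebraic groups, and it is surjective on fundamental groups tensored with $\QQ$. That is, $H^1(F_b,\QQ)\to H^1(O,\QQ)$ is surjective. The target is pure of weight one and has dimension at least $2\dim Z$.
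\end{proof}

\subsection{A local torus action}
Fix $b\in B$ and a small analytic neighbourhood $U$ of $b$ such that $X_U=f^{-1}(U)$ retracts onto $F_b$.

\begin{lem}\label{lem:torus}
The torus $H^1(F_b,\RR)/H^1(F_b,\ZZ)$ acts on $X_U$, over $U$, by biholomorphisms preserving $\omega$. For integral classes $u$ and $v$, the period of $v$ on an orbit of the circle defined by $u$ is $\psi(u,v)$.
\end{lem}

\begin{proof}
For $t\in U\cap B^\circ$, let $\gamma_u\in H_1(F_t,\ZZ)$ be the cycle $\psi(u,-)$. It is a lattice vector in the Lie algebra of translations of $F_t$. These vectors form a vertical holomorphic vector field $\xi_u$ over $U\cap B^\circ$ whose flow at time one is the identity. The fields $\xi_u$ commute, and
\[
\iota_{\xi_u}\omega=\pm f^*\lambda_u,\qquad\text{where }\lambda_u=f_*\big(\omega\wedge c_1(\eta)^{m-1}\wedge u\big).
\]
Here $c_1(\eta)$ and $u$ are represented by closed smooth forms on $\pi^{-1}(X_U)$. Since the fibres are Lagrangian, $\lambda_u$ has type $(1,0)$.

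The direct image of the same form by the proper map $f\pi$ is a closed current on $U_{\reg}$ with locally integrable coefficients, and it extends $\lambda_u$. A closed current of type $(1,0)$ is a holomorphic form. So $\xi_u$ extends to $X_{\reg}\cap f^{-1}(U_{\reg})$ as a locally Hamiltonian field. By Proposition \ref{prop:bound}(2), the complement of this set has codimension at least two, so $\xi_u$ extends to the normal space $X_U$. It is complete because it is vertical and $f$ is proper. The remaining assertions follow by density.
\end{proof}

\subsection{The strings}

\begin{thm}\label{thm:strings}
There are local systems $\mathscr L_Z$ with finite monodromy, almost all zero, such that
\[
Rf_*\cS\simeq\bigoplus_{Z\subset B}\ \bigoplus_{l=0}^{2\dim Z}\IC(Z,\Lambda^l\mathbb H_Z\otimes\mathscr L_Z)[-l]\langle\codim Z\rangle .
\]
If $\mathscr L_Z\ne0$, then $\mathbb H_Z$ has rank $2\dim Z$.
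\end{thm}

\begin{proof}
Put $\mathcal K=Rf_*\cS$. By the decomposition theorem, $\mathcal K\simeq\bigoplus_{Z,k}\IC(Z,\mathbb L_Z^k)[-k]$, where $\mathbb L_Z^k$ is a variation of Hodge structure of weight $k$ on $Z^\circ$. Fix a support $Z$, of dimension $d$. Proposition \ref{prop:top}, applied to $\cS$ and to its Verdier dual, shows that
\begin{equation}\label{eq:range}
\mathbb L_Z^k=0\quad\text{unless}\quad2m-2d\le k\le2m .
\end{equation}
Let $i\colon Z^\circ\to B$ be the inclusion. For a complex $\mathcal G$, let $\Phi^k(\mathcal G)$ be the image of $\mathcal H^k(i^!\mathcal G)\to\mathcal H^k(i^*\mathcal G)$. The support and cosupport conditions give $\Phi^k(\mathcal K)=\mathbb L_Z^k$. So the cup product defines maps $i^*R^1f_*\QQ\otimes\mathbb L_Z^k\to\mathbb L_Z^{k+1}$, which are morphisms of mixed Hodge structures on the stalks. By purity $W_0$ acts by zero. Thus $\mathbb L_Z^\bullet$ is a graded module over $\Lambda^\bullet\mathbb H_Z$. We claim that its stalk at $b\in Z^\circ$ is free.

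Choose a lattice $H\subset H^1(F_b,\ZZ)$ such that $H_\QQ$ is a complement of $W_0$. The torus $T=H_\RR/H$ acts on $X_U$ by Lemma \ref{lem:torus}, and it preserves the leaves. After replacing $H$ by a multiple, the loops in $T$ have trivial monodromy on all the $\cL_L$. Then the pullbacks of $\cS$ to $T\times X_U$ by the action and by the projection are isomorphic, by Deligne's construction of intersection complexes.

By Lemma \ref{lem:H1}(2), $\psi$ defines an isogeny $\psi\colon T\to T^*=\operatorname{Hom}(H,\RR/\ZZ)$. The classes in $H$ are represented by a continuous map $\phi\colon X_U\to T^*$. By Lemma \ref{lem:torus}, the map $(t,x)\mapsto\phi(tx)-\phi(x)-\psi(t)$ lifts to a function $\kappa$ with values in $\operatorname{Lie}T^*$ and with $\kappa(0,x)=0$. It satisfies $\kappa(s+t,x)=\kappa(s,tx)+\kappa(t,x)$. After adding $\int_T\kappa(s,x)\,ds$ to $\phi(x)$, we therefore have $\phi(tx)=\psi(t)+\phi(x)$.

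Put $N=\phi^{-1}(0)$. The action map $\sigma\colon T\times N\to X_U$ is the base change of the isogeny $\psi$, so it is a finite covering. It follows that $\mathcal K|_U$ is a direct summand of
\[
R(f\sigma)_*\sigma^*\cS\simeq H^\bullet(T,\Bbbk)\otimes R(f|_N)_*(\cS|_N),
\]
compatibly with cup products. Under $\sigma^*$, the space $H_\QQ$ is identified with $H^1(T,\QQ)$. Applying $\Phi^\bullet$, we see that $\mathbb L_{Z,b}^\bullet$ is a direct summand of a free graded module over the exterior algebra of $H$. Hence it is free.

By Lemma \ref{lem:H1}(3), $\mathbb H_Z$ has rank at least $2d$. Freeness and \eqref{eq:range} force the rank to be $2d$, and force all the generators to lie in degree $2m-2d$. So the cup product gives isomorphisms of variations of Hodge structure
\[
\Lambda^l\mathbb H_Z\otimes\mathbb L_Z^{2m-2d}\simeq\mathbb L_Z^{2m-2d+l}.
\]
The polarisation gives $\Lambda^{2d}\mathbb H_Z\simeq\QQ(-d)$. We take $\mathscr L_Z=\mathbb L_Z^{2m}(m)$. It is a direct summand of $\cT|_{Z^\circ}$, so it has finite monodromy and type $(0,0)$.
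\end{proof}

\begin{cor}\label{cor:determine}
Let $f\colon(X,\alpha)\to B$ and $f'\colon(Y,\beta)\to B$ be twisted Lagrangian fibrations whose generic fibres are torsors under isogenous abelian varieties. Let $\cT$ and $\cT'$ be their sheaves \eqref{eq:T}. If $\cT|_{Z^\circ}\simeq\cT'|_{Z^\circ}$ for every irreducible $Z\subset B$, then $Rf_*\cS(X,\alpha)\simeq Rf'_*\cS(Y,\beta)$.
\end{cor}

\begin{proof}
The variations $\mathbb H_Z$ are the same for $f$ and $f'$. By Theorem \ref{thm:strings} and Proposition \ref{prop:top}, $\cT|_{Z^\circ}$ is the direct sum of $\mathscr L_Z$ and of the contributions of the strings whose support strictly contains $Z$. By induction on $\codim Z$, these contributions are the same for $f$ and $f'$. All the local systems involved are semisimple, so we may cancel them and obtain $\mathscr L_Z\simeq\mathscr L'_Z$.
\end{proof}

\section{Volumes of the fibres}\label{sec:vol}

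\subsection{The leading term}
To construct the dual fibration we must work with spaces that are not yet known to be symplectic. By a \emph{model} over $B$ we mean the following data:
\begin{itemize}
\item a smooth variety $W$ of dimension $2m$, projective and surjective over $B$;
\item a simple normal crossing divisor $\sum E_i$ on $W$ that does not dominate $B$;
\item a regular $2m$-form $\Omega$ with divisor $\sum(a_i-1)E_i$;
\item a Brauer class $\alpha$ on $W\setminus\bigcup E_i$.
\end{itemize}
The main example is $(\tX,\omega^m,\alpha)$. For any model, formula \eqref{eq:T} defines integers $d_I$ and a sheaf $\cT_W$. We say that $W$ is \emph{admissible along} $Z\subset B$ if the fibre of $E_I^\circ$ over a general point of $Z$ has dimension at most $d_I$, with strict inequality when $|I|\ge2$.

By Lemma \ref{lem:dI}, $\tX$ is admissible along every $Z$. Every model is admissible along every prime divisor of $B$. Indeed, the fibre in question then has dimension at most $m$ for $I=\emptyset$, and at most $m+1-|I|$ otherwise.

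Spread out the data over a finitely generated subring $R\subset\CC$ which is smooth over $\ZZ$, and in which the order of $\alpha$ and a prime $\ell$ are invertible. We enlarge $R$ when necessary, and we identify $\overline\QQ_\ell$ with $\CC$. Let $z\in B(\mathbb F_q)$. Let $F$ be the unramified $p$-adic field with residue field $\mathbb F_q$, and lift the map $R\to\mathbb F_q$ underlying $z$ to its ring of integers $\cO_F$. Put
\[
I_W(z)=q^m\int_{W(\cO_F)_z}\mathbf e(\alpha(x))\,|\Omega|,
\]
where $W(\cO_F)_z$ is the set of points whose reduction lies over $z$. We write $z_s$ for $z$ regarded as a point over $\mathbb F_{q^s}$.

\begin{lem}\label{lem:leading}
Suppose that $W$ is admissible along $Z$. For every closed point $z$ in a dense open subscheme of the $R$-model of $Z$,
\[
I_W(z_s)=\operatorname{tr}(\mathrm{Frob}_z^s\mid\cT_W)+O(q^{-s/2})\qquad\text{as }s\to\infty .
\]
\end{lem}

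\begin{proof}
To ease the notation we write $q$ for $q^s$. Let $w\in E_I^\circ(\mathbb F_q)$. In local coordinates, the set of points that reduce to $w$ has volume
\[
q^{-2m}\prod_{i\in I}\frac{q-1}{q^{a_i}-1}=O(q^{-m-d_I}).
\]
By admissibility, the strata with $|I|\ge2$ contribute $O(q^{-1})$ to $I_W$.

If $I=\emptyset$, the integrand is $1$ on this set, since $\Br(\cO_F)=0$. If $I=\{i\}$, let $\rho$ be the eigenvalue of Frobenius on the stalk of $\cR_i$ at $w$. By the functoriality of residues \cite[\S3.7]{CTS}, the integrand equals $\rho^k$ on the points that meet $E_i$ with multiplicity $k$. (This fixes our sign convention for residues.) The contribution of $w$ to $I_W$ is therefore
\[
q^{-m}(q-1)\sum_{k\ge1}\rho^kq^{-ka_i}=q^{-d_i}\big(\rho+O(q^{-1})\big).
\]
For $|I|\le1$, we now sum over the points $w$ of the fibre of $E_I^\circ$ over $z$, which has dimension at most $d_I$. By the Grothendieck--Lefschetz formula and Deligne's bounds, the result is the trace of Frobenius on the group $H_c^{2d_I}(\cR_I)(d_I)$ of that fibre, up to $O(q^{-1/2})$.
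\end{proof}

\begin{cor}\label{cor:cheb}
Let $W$ and $W'$ be models that are admissible along $Z$. If $I_W(z)=I_{W'}(z)$ for all points $z$ over finite fields, then $\cT_W|_{Z^\circ}\simeq\cT_{W'}|_{Z^\circ}$.
\end{cor}

\begin{proof}
On a normal dense open subscheme of the $R$-model of $Z$, both sheaves are lisse. Their monodromy groups are finite, since they consist of monomial matrices whose entries are roots of unity of bounded order. The difference of the traces of $\mathrm{Frob}_z^s$ is thus periodic in $s$. It tends to zero by Lemma \ref{lem:leading}, so it vanishes. By Chebotarev's theorem the two representations are isomorphic. We conclude by base change to $\CC$.
\end{proof}

\subsection{Tate duality}
The following lemma is essentially due to Groechenig, Wyss and Ziegler \cite{GWZ1}. We include the proof.

\begin{lem}\label{lem:tate}
Let $(P,\alpha)$ and $(Q,\beta)$ be dual over a $p$-adic field $F$. Let $\lambda\colon A\to A^\vee$ be a polarisation of degree prime to $p$, and let $\nu$ be an invariant volume form on $A^\vee$. Then
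\[
\int_{P(F)}\mathbf e(\alpha(x))\,|\lambda^*\nu|=\int_{Q(F)}\mathbf e(\beta(y))\,|\nu| .
\]
\end{lem}

\begin{proof}
Let $\mathcal P$ be the twisted Poincar\'e bundle. If $P(F)$ and $Q(F)$ are both empty, there is nothing to prove.

Suppose that $x\in P(F)$ and $Q(F)=\emptyset$. For $a\in A(F)=\Pic^0(Q)(F)$, the line bundle $\mathcal P_{x+a}\otimes\mathcal P_x^{-1}$ on $Q$ represents $a$ and is twisted by the constant class $\alpha(x)-\alpha(x+a)$. This class is therefore the obstruction to representing $a$ by an untwisted line bundle. Up to sign, that obstruction is the Tate pairing of $a$ with $[Q]\in H^1(F,A^\vee)$. The pairing is perfect \cite[I, \S3]{Mil} and $[Q]\ne0$. So the left integrand is a constant times a non-trivial character of $A(F)$, and both sides vanish. The case with $P$ and $Q$ exchanged is symmetric.

Suppose finally that both torsors have points. The fibre of $\mathcal P$ at $(x,y)$ is a twisted vector space of dimension one, so $\alpha(x)=\beta(y)$ for all $x$ and $y$. It remains to show that $A(F)$ and $A^\vee(F)$ have the same volume. Equivalently, the kernel and the cokernel of $\lambda\colon A(F)\to A^\vee(F)$ must have the same order. The group $\Gamma=\ker\lambda$ is its own Cartier dual. By Tate duality, the cokernel is its own orthogonal in $H^1(F,\Gamma)$. By the local Euler characteristic formula \cite[I, \S2]{Mil},
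\[
|H^1(F,\Gamma)|=|H^0(F,\Gamma)|\,|H^2(F,\Gamma)|=|\Gamma(F)|^2 .
\]
So the cokernel has order $|\Gamma(F)|$.
\end{proof}

Consider now two models $(W,\Omega,\alpha)$ and $(W',\Omega',\beta)$ in one of the following situations.
\begin{enumerate}
\item[(a)] The generic fibres are dual. In this case we fix a polarisation $\lambda\colon A\to A^\vee$.
\item[(b)] We have $\alpha=\beta=0$, and the generic fibres are $A$-torsors which generate the same subgroup of $H^1(K,A)$. In this case we put $\lambda=\mathrm{id}_A$.
\end{enumerate}
Write $\Omega'=\nu\wedge\mu$, where $\nu$ is an invariant volume form on the generic fibre and $\mu$ is a rational $m$-form on $B$. Then $\Omega=h\,\lambda^*\nu\wedge\mu$ for some $h\in K^*$. We call the models \emph{matched} if $h$ is a unit on $B$.

\begin{prop}\label{prop:matched}
If $W$ and $W'$ are matched and admissible along $Z$, then $\cT_W|_{Z^\circ}\simeq\cT_{W'}|_{Z^\circ}$.
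\end{prop}

\begin{proof}
Shrink $B^\circ$ so that all the data on the generic fibres extend over it. Enlarge $R$ so that $h$ and $\deg\lambda$ are units over $R$. By properness and Fubini's theorem,
\[
I_W(z)=q^m\int_{b\in B(\cO_F)_z\cap B^\circ(F)}\Big(\int_{W_b(F)}\mathbf e(\alpha(x))\,|\lambda^*\nu|\Big)|\mu| ,
\]
and similarly for $W'$. In case (a) the inner integrals agree by Lemma \ref{lem:tate}. In case (b) there are morphisms in both directions between the two torsors. So $W_b(F)$ and $W'_b(F)$ are either both empty or both isomorphic to $A_b(F)$. In either case $I_W=I_{W'}$, and Corollary \ref{cor:cheb} applies.
\end{proof}

\begin{lem}\label{lem:unit}
In situation \textup{(a)} or \textup{(b)}, the models $\tX$ and $\widetilde Y$ of two twisted Lagrangian fibrations $f$ and $f'$ are matched.
\end{lem}

\begin{proof}
Let $U\subset B$ be a relatively compact analytic open set. Integration along the complex fibres gives
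\[
\deg\lambda\int_{f'^{-1}(U)}|h\Omega'|^2=\int_{f^{-1}(U)}|\Omega|^2 .
\]
The right side is finite, because $\Omega$ is regular on $\tX$. So $h\Omega'$ has no poles on $Y_{\reg}$, where $\Omega'$ has no zeros. Hence $h$ is regular on $Y$, and so on $B$. By symmetry $h^{-1}$ is regular too.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
The models $\tX$ and $\widetilde Y$ are matched by Lemma \ref{lem:unit}, and they are admissible along every subvariety by Lemma \ref{lem:dI}. We conclude by Proposition \ref{prop:matched} and Corollary \ref{cor:determine}.
\end{proof}

Sacc\`a \cite{Sac} used the minimal model program to compactify Lagrangian fibrations that are given in codimension one. In the next proof only the generic fibre is given, and Proposition \ref{prop:matched} supplies the information in codimension one.

We use the following theorem of Birkar \cite[Thm 1.8]{Bir}. Let $W'\to B$ be a projective surjective morphism of normal varieties with connected fibres. Let $(W',\Delta)$ be a $\QQ$-factorial dlt pair with $K_{W'}+\Delta\sim_\QQ M\ge0$. Assume that $M$ is \emph{very exceptional}: it does not dominate $B$, and every prime divisor of $B$ is the image of a prime divisor of $W'$ that is not a component of $M$. Then a minimal model program over $B$, with scaling of an ample divisor, terminates with a model on which the transform of $M$ is zero.

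\begin{proof}[Proof of Theorem \ref{thm:exist}]
We first construct the symplectic form. The torsors $P$ and $Q$ have finite order. So there are finite \'etale maps $\tau\colon P\to A^\vee$ and $\tau'\colon Q\to A^\vee$, equivariant for a multiple of $\lambda$ and for a multiple of the identity respectively. Shrink $B^\circ$ so that these maps and the class $\beta$ extend over it.

Locally over $B^\circ$, the deck transformations of $\tau$ are translations by torsion sections. They belong to the torus of Lemma \ref{lem:torus}, so they preserve $\omega$. Thus $\omega$ descends to the symplectic form $(\deg\tau)^{-1}\operatorname{tr}_\tau\omega$ on $A^\vee_{B^\circ}$. Let $\omega'$ be its pullback by $\tau'$. It is a symplectic form on $Q_{B^\circ}$ for which the fibres are Lagrangian.

Let $W'$ be a smooth variety, projective over $B$, which contains $Q_{B^\circ}$ as the complement of a simple normal crossing divisor $\sum E'_i$. Traces and pullbacks by generically finite rational maps preserve regular forms on smooth varieties that are proper over $B$. So $\omega'$ is regular on $W'$, and $(W',\omega'^m,\beta)$ is a model. It is matched with $\tX$, since by construction $h$ is a constant.

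Let $D$ be a prime divisor of $B$ contained in $B\setminus B^\circ$. By Proposition \ref{prop:matched},
\[
\cT_{\tX}|_{D^\circ}\simeq\cT_{W'}|_{D^\circ}.
\]
The term $I=\emptyset$ on the left is the permutation local system on the irreducible components of the fibres of $f$. So the left side has a non-zero global section. The only terms that contribute on the right are those of the divisors $E'_i$ which dominate $D$ and have $a'_i=1$. A non-zero section of such a term gives a non-zero flat section of $\cR'_i$ on a dense open subset of $E'_i$. Hence some $E_i'$ dominating $D$ satisfies
\[
\operatorname{ord}_{E'_i}(\omega'^m)=0\quad\text{and}\quad\partial_{E'_i}\beta=0 .
\]

Let $\Delta$ be one half of the sum of the $E'_i$ along which $\beta$ is ramified. We have just shown that the divisor $M=\operatorname{div}(\omega'^m)+\Delta\sim_\QQ K_{W'}+\Delta$ is very exceptional. Birkar's theorem gives a birational contraction $W'\dashrightarrow Y$ over $B$ which contracts every component of $M$ and does not change the generic fibre.

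The form $\omega'$ is regular and non-degenerate in codimension one on $Y$, and hence on $Y_{\reg}$. It extends to the resolutions of $Y$, because it is regular on $W'$. So $Y\to B$ is a Lagrangian fibration. The class $\beta$ is unramified along every divisor of $Y$, so it extends to $Y_{\reg}$ by purity for the Brauer group \cite[\S3.7]{CTS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hts}]
The twisted universal line bundle shows that $(P,0)$ and $(Q,\beta)$ are dual. Since $\cS(X,0)=\Bbbk_X$, the statement follows from Theorems \ref{thm:exist} and \ref{thm:dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chi}]
Repeat the proofs of Theorems \ref{thm:exist} and \ref{thm:dual} in situation (b), with $A$ in place of $A^\vee$ and with $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:summand}]
With coefficients in $\Bbbk$, part (1) is given by the summand of the open leaf in Theorem \ref{thm:hts}. Both complexes are semisimple, so we may forget the $\Bbbk$-structure and compare multiplicities to obtain the rational statement. In part (2), $\cL_L$ is a non-zero permutation local system, so it contains the constant one. The complex $Rf'_*\IC(\overline L,\Bbbk)$ is non-zero at a general point of $f'(\overline L)$, so this variety is one of its supports.
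\end{proof}

\subsection{Dolbeault moduli spaces}

\begin{proof}[Proof of Theorem \ref{thm:hitchin}]
We refer to \cite{MM} for the following facts. The space $M(n,d)$ is a symplectic variety whose smooth locus is the stable locus, and whose leaves are the strata by polystable type. The Hitchin map is a Lagrangian fibration. Its generic fibre is the Picard variety of degree $d'=d+n(n-1)(g-1)$ of the generic spectral curve.

Define $e'$ in the same way. The Deligne pairing is a line bundle of weights $(d',e')$ on the product of the Picard stacks of degrees $e'$ and $d'$, and it induces the autoduality of the Jacobian. The classes $\theta_d$ and $\theta_e$ are killed by $n$, since the twisted universal bundles have rank $n$. Hence the generic fibres of $(M(n,e),-d\theta_e)$ and $(M(n,d),e\theta_d)$ are dual, and Theorem \ref{thm:dual} gives the isomorphism.

Let $\mathcal E_1\oplus\dots\oplus\mathcal E_r$ be a point of $L$. Up to a smooth factor, the stack of semistable Higgs bundles near this point is $[\mu^{-1}(0)/\mathbb G_m^r]$, where $\mu$ is the moment map on $\bigoplus_{i\ne j}\operatorname{Ext}^1(\mathcal E_i,\mathcal E_j)$. The slice to $L$ is the corresponding hypertoric variety. Its functions are generated by the products of coordinates along oriented cycles. It has a symplectic resolution whose central fibre has $(r-1)!$ components, all of dimension $c_L$; see \cite{MM} and \cite[Cor. 6.20]{dCHM}. By Example \ref{ex:res}, the slice has exactly $(r-1)!$ critical divisors centred at the origin.

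We construct them as follows. Give weight $0$ to the coordinates on $\operatorname{Ext}^1(\mathcal E_i,\mathcal E_j)$ for $i<j$, and weight $1$ for $i>j$. The moment map and the symplectic form have weight $1$. An oriented cycle has positive weight, equal to the number of times that it winds around the cyclic order $(1,\dots,r)$. So we obtain a positive grading on the slice. It defines a divisor $E$ centred at the origin, whose log discrepancy is the weight of the volume form, namely $c_L$. This divisor depends only on the cyclic order, and the weights of the $3$-cycles show that distinct cyclic orders give distinct divisors. There are $(r-1)!$ cyclic orders, so we have found all the critical divisors.

To compute the residue, pass to the strict henselisation of the valuation ring of the corresponding divisor over $M(n,d)$. The gerbe is trivial over its fraction field, and we choose a universal Higgs bundle there. In the local model, the extensions of this bundle to a semistable family are given by the cocharacters of $\mathbb G_m^r$ that keep all the coordinates integral. Up to a sign convention, these are the vectors $(k_1,\dots,k_r)\in\ZZ^r$ with
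\[
k_1\le k_2\le\dots\le k_r\le k_1+1 .
\]
They form a single chain of lattices, on which multiplication by a uniformiser acts as the shift by $r$ steps. The successive quotients are the $\mathcal E_i$, in the given cyclic order or its opposite according to the convention. In particular the cyclic order does not depend on the local model.

The Galois group of the residue field acts by shifts on the chain modulo homothety. This defines a character with values in $\frac1r\ZZ/\ZZ$, which is determined by the way the summands are permuted. The chain trivialises the image of the gerbe under the valuation, after extending the value group from $\ZZ$ to $\frac1r\ZZ$. The class of this image in $H^2(-,\ZZ)$ is therefore the Bockstein of the character; that is, the character is the residue of $\theta_d$ up to sign. Thus the monodromy of $\cL_L$ permutes the cyclic orders, and a rotation by $k$ steps acts on the corresponding line by $\exp(\pm2\pi i\,ek/r)$. This is the representation $\Ind_{C_r}^{\mathfrak S_r}\zeta^e$.
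\end{proof}

Suppose finally that $e$ is coprime to $n$. A permutation that preserves the ranks of the summands and is conjugate into $C_r$ has order dividing $n$. Since the characters of $\mathfrak S_r$ are rational, $\Ind\zeta^e$ and $\Ind\zeta$ have the same trace on it. So $\cL_L$ is the local system of \cite{MM,dCHM}. The leaves with a repeated summand lie over non-reduced spectral curves. Hence Theorem \ref{thm:hitchin} restricts to \cite[Thm 1.1]{MM} on the reduced locus.

\end{document}
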